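# The Kupka–Smale theorem for semilinear parabolic equations and systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for a generic nonlinearity, all equilibria and periodic orbits of $u_t=\Delta u+f(x,u,\nabla u)$ are hyperbolic and their invariant manifolds are transverse, in every space dimension. This solves the problem left open by Brunovský, Joly and Raugel. We prove the same theorem for systems, including reaction–diffusion systems $u_t=D\Delta u+f(x,u)$ in which only the reaction term is perturbed. The conclusion also holds almost surely after a small random perturbation.

## 1. Introduction

Let $d\ge1$. Let $\Omega$ be either a bounded connected $C^{2,\beta}$ domain in $\mathbb R^d$, with homogeneous Dirichlet or Neumann conditions, or a flat $d$-torus. Fix $D=\operatorname{diag}(D_1,\dots,D_N)$ with all $D_a>0$, and consider

$$u_t=D\Delta u+f(x,ju),\qquad u(x,t)\in\mathbb R^N. \tag{1}$$

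We treat two classes of equations.

* **(A)** $N\ge1$ and $ju=(u,\nabla u)$, with values in $J=\mathbb R^N\times\mathbb R^{N\times d}$.
* **(B)** $N\ge2$ and $ju=u$, with values in $J=\mathbb R^N$.

Write $\mathcal F^r=C^r(\overline\Omega\times J,\mathbb R^N)$. Fix $\nu>\max(d,2)$ and $\frac12+\frac d{2\nu}<\alpha<1$. Equation (1) generates a local semiflow $S_f(t)$ on the fractional power space $X=X^\alpha\subset C^1(\overline\Omega)$ of the Laplacian in $L^\nu$.

A *critical element* $\gamma$ is an equilibrium or a nonconstant periodic orbit. Let $T$ be its minimal period, with $T=1$ for an equilibrium. Its *monodromy* $\Pi$ is the derivative of $S_f(T)$ at a point of $\gamma$. The nonzero eigenvalues of this compact operator are the *multipliers*. Let $n(\gamma)$ be the number of multipliers of modulus one, counted with algebraic multiplicity. An equilibrium is *hyperbolic* if $n(\gamma)=0$, and a periodic orbit is hyperbolic if $n(\gamma)=1$.

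A *connecting orbit* is a solution on $\mathbb R$, neither constant nor periodic, that approaches critical elements $\gamma_\pm$ as $t\to\pm\infty$. We call $f$ **Kupka–Smale** if all critical elements are hyperbolic and every connecting orbit satisfies
$$T_{u(t)}W^u(\gamma_-)+T_{u(t)}W^s_{\rm loc}(\gamma_+)=X\quad\text{for large }t.$$

### Previous results

Kupka [13] and Smale [16] proved that this property is generic for vector fields. For a PDE one may perturb only $f$, and such perturbations are not local in phase space. The following was known for scalar equations.

* On an interval, the equation is gradient and transversality is automatic (Henry [8], Angenent [1]).
* On the circle, Joly and Raugel proved generic hyperbolicity [11]. Using work of Czaja and Rocha, they then proved the generic Morse–Smale property [12]. These proofs use the zero number, a tool specific to one space dimension.
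* For $f=f(x,u)$ in any dimension, the equation is gradient and has no periodic orbits. Brunovský and Poláčik [4] proved generic transversality.
* For $f(x,u,\nabla u)$ and $d\ge2$, the dynamics can be chaotic. The best result is due to Brunovský, Joly and Raugel [3]: orbits connecting *hyperbolic* critical elements are generically transverse. They also discuss extending this to systems.

The full Kupka–Smale theorem for the last class had been announced (see [12]). The claim was withdrawn in [3] after M. Percie du Sert found a gap, and generic hyperbolicity of periodic orbits is stated there as an open problem. For general systems I know of no Kupka–Smale theorem, even when $d=1$.

### New results

**Theorem 1.** *In each of the classes (A) and (B), for every $d\ge1$ and $2\le r\le\infty$, the Kupka–Smale nonlinearities form a residual subset of $\mathcal F^r$ in the Whitney topology.*

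Since $\mathcal F^r$ is a Baire space, they are dense. Class (A) with $N=1$ is the problem of [3]. Class (B) does not follow from class (A), because it allows fewer perturbations.

We also prove a probabilistic version. Put $K_R=\overline\Omega\times\{\zeta\in J:|\zeta|\le R\}$ and $C^m_R=C^m(K_R,\mathbb R^N)$. A *random family* is a series
$$f_\omega=f+\sum_{k\ge1}\omega_kg_k,\qquad f,g_k\in\mathcal F^\infty,$$
where the $\omega_k$ are independent and uniform on $[-1,1]$. We require, for all $m$ and $R$, that $\sum_k\|g_k\|_{C^m_R}<\infty$ and that the $g_k$ span a dense subspace of $C^m_R$.

**Theorem 2.** *In each of the classes (A) and (B), every random family $f_\omega$ is almost surely Kupka–Smale.*

Thus the property is prevalent in the sense of Hunt, Sauer and Yorke. One may take the $g_k$ to be small multiples of the monomials (trigonometric in $x$ on a torus), so real-analytic perturbations suffice.

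### Method

The main difficulty is to move multipliers off the unit circle. We study the sum $\Lambda$ of $\log|\mu|$ over the multipliers $\mu$ near the circle, which is smooth whatever their multiplicities. Its first variation gives a pointwise relation that is hard to exploit, so we use its second variation.

For two perturbations concentrated at nearby points of space-time, the second variation equals a smooth term plus the heat kernel times an adjoint Floquet solution. If it vanishes identically, the singularity of the heat kernel forces that solution to vanish to infinite order. This leaves only the trivial multiplier.

The second new ingredient is a local rigidity property, proved in class (B) by counting jets. It replaces both the zero number and the nodal set analysis of [3].

Perturbing where $(x,t)\mapsto(x,ju)$ is injective is an idea from [11, 3]. Lemma 4 below resembles the "regular points" argument of Floer, Hofer and Salamon [5]. Comparing a singular operator with a smooth one is in the spirit of Henry's work on domain perturbation [9].

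## 2. Standard facts

We write $z=(x,t)$, $z'=(y,s)$ and $H=L^2(\Omega,\mathbb R^N)$. The $u$-component of $\zeta\in J$ is $\zeta^0$. Let $\mathcal D$ be the space of compactly supported elements of $\mathcal F^\infty$. A *box* is a product of a ball and an interval, relatively compact in $\Omega\times\mathbb R$. A smooth function is *flat* at a point if its Taylor series there is zero.

Let $W$ be a Banach space. A map on an open subset of $W\times C^2_R$ is *regular* if, for each $k\ge1$, its restriction to $W\times C^{k+1}_R$ is $C^k$.

**(F1) Smooth dependence** ([7, §3.4], [3, §2]). The map $(t,u_0,f)\mapsto S_f(t)u_0$ is regular on the open set where $t>0$ and the solution exists on $[0,t]$ with $|ju|<R$. If $f$ is smooth, solutions are smooth in the interior for $t>0$.

**(F2) Linear theory** ([7, Ch. 7], [6, Ch. 9]). Let $f$ be smooth and let $u$ be a bounded solution on $\mathbb R$. The linearized system is
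$$Lv:=v_t-D\Delta v-A(z)jv=0,\qquad A=\partial_\zeta f(x,ju).$$
Its evolution operator $U(t,s)$ acts on $X$ and on $H$, and maps $H$ compactly into $X$ for $t>s$. Multipliers are therefore the same in both spaces. On bounded time intervals, $\|jU(t,s)\|_{L^2\to L^2}\le C(t-s)^{-1/2}$. Both $L$ and its formal adjoint $L^*$ are hypoelliptic in $\Omega\times\mathbb R$.

**(F3) Green matrix.** The kernel $G(z,z')$ of $U(t,s)$, extended by zero for $t<s$, is smooth off the diagonal of $(\Omega\times\mathbb R)^2$. For $m=0,1$ and $\eta>0$,
$$r^{d+m}(\nabla_x^mG)\big((y+r\xi,s+r^2\eta),z'\big)\longrightarrow\nabla^m_\xi G_0(\xi,\eta)\quad\text{as } r\downarrow0, \tag{2}$$
where $G_0=\operatorname{diag}\big((4\pi D_a\eta)^{-d/2}e^{-|\xi|^2/(4D_a\eta)}\big)$.

On $\mathbb R^d$, with smooth compactly supported $A$, these are standard properties of Levi's fundamental matrix $\Gamma$ [6, Ch. 9]. They transfer to $\Omega$ by a cutoff $\chi(x)$ equal to one near $y$: the difference $G-\chi\Gamma$ solves the boundary problem with the smooth source $-[L,\chi]\Gamma$.

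**(F4) Unique continuation.** Let $v$ be smooth on $\Omega\times I$. Suppose that, for one choice of sign, $|v_t\pm D\Delta v|\le C(|v|+|\nabla v|)$ on each compact set. If $v$ vanishes near $(x_0,t_0)$, then $v(\cdot,t_0)=0$.

For $N=1$ see [15, 17]. The same proof applies to systems. Indeed, the Carleman estimate of [17, §3] has a weight independent of the diffusion constant, and a large parameter multiplying both $|v|^2$ and $|\nabla v|^2$. Summing over components absorbs the coupling.

Together with backward uniqueness [2], this shows that two solutions of (1) on $\mathbb R$ that agree on an open subset of $\Omega\times\mathbb R$ are identical. It also shows that $\{u_t\ne0\}$ is dense unless $u$ is an equilibrium.

**(F5) Invariant manifolds with parameters** ([10]; see also [3, §3]). Let $\gamma$ be hyperbolic for $f_0\in C^2_R$, with $|ju|<R$ on $\gamma$, and let $u_*\in\gamma$. For an equilibrium put $\Sigma=X$ and $\mathcal P_f=S_f(1)$. For a periodic orbit let $\mathcal P_f$ be the Poincaré map of a transverse hyperplane $\Sigma$ through $u_*$.

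There is a neighbourhood $Q=Q^u\times Q^s$ of $u_*$ in $\Sigma$, with $\dim Q^u<\infty$, such that the following holds for $f$ near $f_0$. The local unstable and stable manifolds $V^u_f$ and $V^s_f$ consist of the points with a backward, respectively forward, $\mathcal P_f$-orbit in $Q$. They are the graphs over $Q^u$ and $Q^s$ of regular maps.

## 3. Rigidity and localized perturbations

A *local solution* is a smooth solution of (1) on an open subset of $\Omega\times\mathbb R$, with no boundary condition.

**Definition.** A nonlinearity $f\in\mathcal F^\infty$ is *rigid* if the following hold for all local solutions $u,w$ and all smooth scalar functions $\tau,c$.

* **(R1)** If $ju(x,t)=(jw)(x,\tau(x,t))$ and $u_t\ne0$ on an open set, then $\tau-t$ is locally constant there.
* **(R2)** If $v$ solves the linearization along $w$, and $jv=c\,jw_t$ and $w_t\neq0$ on an open set, then $c$ is locally constant there.

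**Lemma 3.** *In class (A), every smooth $f$ is rigid. In class (B), every random family is almost surely rigid.*

*Proof.* In (R1) we have $u_t=\tau_tw_t$, so $\tau_t\ne0$ and $w_t\ne0$. If $\nabla\tau\equiv0$, the equations for $u$ and $w$ give $(\tau_t-1)w_t=0$. Similarly, if $\nabla c\equiv0$ in (R2), the equations for $v$ and $w_t$ give $c_tw_t=0$. It therefore suffices to show that $\nabla\tau$ and $\nabla c$ vanish.

In class (A), differentiate $u=w(x,\tau)$ or $v=cw_t$ in $x$ and compare with the hypothesis on gradients. This gives $w_t\otimes\nabla\tau=0$ or $w_t\otimes\nabla c=0$, as required.

In class (B), subtracting the two equations gives, respectively,
$$2\nabla\tau\cdot\nabla w_t+|\nabla\tau|^2w_{tt}+(\Delta\tau)w_t-(\tau_t-1)D^{-1}w_t=0, \tag{3}$$
$$2\nabla c\cdot\nabla w_t+(\Delta c)w_t-c_tD^{-1}w_t=0. \tag{4}$$
In (3) the derivatives of $w$ are evaluated at $(x,\tau(x,t))$, and $(x,\tau)$ are local coordinates.

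Suppose that $\nabla\tau\ne0$, or $\nabla c\neq0$, at some point. Translate time so that $t=0$ there, and also $\tau=0$ in the first case. Then (3) or (4) is a linear second-order system $\mathcal Qw=0$ whose principal part is scalar and nonzero at $(x_0,0)$.

We count the possible $k$-jets of $f$ at $(x_0,w(x_0,0))$. Let $n_k=\binom{k+d+1}{d+1}$ be the dimension of the space of scalar $k$-jets in $d+1$ variables.

1. The point $x_0$ and the $(k+2)$-jet of $\tau$ or $c$ contribute at most $d+n_{k+2}$ parameters.

2. With these fixed, $\mathcal Q$ maps $(k+2)$-jets onto $k$-jets. Indeed, this map is triangular with respect to degree. Its diagonal blocks are given by a nonzero homogeneous second-order operator with constant coefficients, which maps homogeneous polynomials of degree $i+2$ onto those of degree $i$. So the $(k+2)$-jet of $w$ contributes $N(n_{k+2}-n_k)$ parameters.

3. Since $w_t\ne0$, the map $(x,t)\mapsto(x,w(x,t))$ is an immersion. The identity $f(x,w)=w_t-D\Delta w$, taken to order $k$, therefore imposes $Nn_k$ independent affine conditions on the $k$-jet of $f$.

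All these conditions are semialgebraic in the jets. Let $F_k$ be the dimension of the space of $k$-jets of $f$ at one point. We conclude that a nonrigid $f$ has a $k$-jet in a fixed semialgebraic subset $\mathcal S_k$ of the jet bundle, with
$$\dim\mathcal S_k\le F_k+d+(N+1)(n_{k+2}-n_k)-(N-1)n_k.$$
Now $n_{k+2}-n_k=O(k^d)$, while $n_k\sim k^{d+1}/(d+1)!$ and $N\ge2$. Fix $k$ with $\dim\mathcal S_k<F_k$. Then $\mathcal S_k$ is a finite union of submanifolds of codimension greater than $d+N$.

Let $O_l\subset\Omega\times\mathbb R^N$ be the open set where the $k$-jets of $g_1,\dots,g_l$ span all $k$-jets. These sets cover $\Omega\times\mathbb R^N$. Fix $(\omega_i)_{i>l}$. The map sending $(x,\zeta,\omega_1,\dots,\omega_l)\in O_l\times\mathbb R^l$ to the $k$-jet of $f_\omega$ at $(x,\zeta)$ is a submersion into the jet bundle. The preimage of $\mathcal S_k$ has dimension less than $l$, so its projection to $\mathbb R^l$ is null. The exceptional set of $\omega$ is $\sigma$-compact, and Fubini's theorem completes the proof. ∎

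For the rest of this section, $f$ is rigid and $u$ is a nonconstant periodic solution or a connecting orbit. Put $\mathbb T=\mathbb R/T\mathbb Z$ in the first case and $\mathbb T=\mathbb R$ in the second. Define
$$\hat u:\Omega\times\mathbb T\to\Omega\times J,\qquad \hat u(x,t)=(x,ju(x,t)).$$
The *graph* of a critical element $\gamma$ is $\{(x,jw(x)):x\in\overline\Omega,\ w\in\gamma\}$.

Call $z$ *good* if $u_t(z)\ne0$ and $\hat u^{-1}(\hat u(z))=\{z\}$. For a connecting orbit, we also require $\hat u(z)$ to lie outside the graphs of $\gamma_\pm$.

**Lemma 4.** *Good points are dense.*

*Proof.* By (F4), every open set contains a box $B_0$ on which some component $u^a_t$ never vanishes. For a solution $w$, put $\kappa_w(x,t)=(x,w^a(x,t))$. Then $\kappa_u|_{B_0}$ is a diffeomorphism onto an open set.

Let $w$ be $u$ itself or, for a connecting orbit, a fixed solution parametrizing $\gamma_-$ or $\gamma_+$. By Sard's theorem, the critical values of $\kappa_w$ on $\Omega\times\mathbb R$ form a $\sigma$-compact null set. Their preimage under $\kappa_u|_{B_0}$ is meagre, and we discard it.

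Cover the regular points of $\kappa_w$ by countably many open sets $O_i$ on which $\kappa_w$ is a diffeomorphism. On the open set $B_0\cap\kappa_u^{-1}(\kappa_w(O_i))$ define a smooth function $\tau_i$ by
$$(x,\tau_i(z))=(\kappa_w|_{O_i})^{-1}(\kappa_u(z)).$$
Let $Z_i$ be the relatively closed subset on which $ju(z)=(jw)(x,\tau_i(z))$. Discard also the nowhere dense sets $Z_i\setminus\operatorname{int}Z_i$.

After doing this for each $w$, Baire's theorem leaves some point $z=(x,t)\in B_0$. Suppose that $ju(x,t)=jw(x,t')$. Then $(x,t')$ lies in some $O_i$, so $z\in Z_i$, and hence $z\in\operatorname{int}Z_i$. By (R1), $u$ agrees near $z$ with the time translate of $w$ by $t'-t$. By (F4) they agree everywhere. This forces $w=u$ and $t'=t$ in $\mathbb T$, so $z$ is good. ∎

**Lemma 5.** *Every good point lies in arbitrarily small boxes $B$, with $u_t\neq0$ on $B$, that have the following two properties.*

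1. *For $h\in C_c^\infty(B,\mathbb R^N)$, there is $g\in\mathcal D$ with $g\circ\hat u=h$ on $\Omega\times\mathbb T$.*
2. *For $M\in C_c^\infty(B,\mathcal L(J,\mathbb R^N))$ with $M\,ju_t=0$, there is $g\in\mathcal D$ with $g\circ\hat u=0$ and $(\partial_\zeta g)\circ\hat u=M$ on $\Omega\times\mathbb T$.*

*Proof.* Let $z_0$ be good. Take a box $B_0\ni z_0$ on which some $u^a_t$ never vanishes.

There is a neighbourhood $O$ of $\hat u(z_0)$ with $\hat u^{-1}(O)\subset B_0$. Otherwise $\hat u(x_i,t_i)\to\hat u(z_0)$ for a sequence outside $B_0$. Along a subsequence, $t_i$ either converges in $\mathbb T$ or tends to $\pm\infty$. Both cases contradict goodness.

After shrinking $O$, the equation $u^a(x,\theta)=\zeta^0_a$, with $(x,\theta)\in B_0$, defines a smooth function $\theta(x,\zeta)$ on $O$. It satisfies $\theta(\hat u(x,t))=t$. Choose a box $B\ni z_0$ and $\chi\in C_c^\infty(O)$ equal to one near $\hat u(\overline B)$. Set, respectively,
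$$g=\chi\,h(x,\theta),\qquad g=\chi\,M(x,\theta)\big(\zeta-(ju)(x,\theta)\big).$$
The first function satisfies (1). The second vanishes along $\hat u$, and its $\zeta$-derivative there is $M(I-ju_t\otimes\partial_\zeta\theta)=M$. ∎

**Lemma 6.** *Let $t_1=T$ in the periodic case, and let $t_1>0$ be arbitrary otherwise. The vectors*
$$\int_0^{t_1}U(t_1,s)\,g(\cdot,ju(s))\,ds,\qquad g\in\mathcal D,$$
*are dense in $X$. For a connecting orbit, this remains true if we require $g\circ\hat u=0$ for $t\notin(0,t_1)$.*

*Proof.* Suppose that $\varphi\in X^*$ annihilates these vectors. Define a distribution on $\Omega\times(0,t_1)$ by
$$\psi(h)=\varphi\Big(\int_0^{t_1}U(t_1,s)h(s)\,ds\Big).$$
Duhamel's formula gives $\psi(Lh)=0$ for every test function $h$. Thus $L^*\psi=0$, and $\psi$ is smooth. By Lemmas 4 and 5(1), $\psi$ vanishes on a dense open set, so $\psi=0$.

Hence, for $0<s<t_1$, the functional $\varphi\circ U(t_1,s)$ vanishes on $C_c^\infty(\Omega)$, and therefore on $H\supset X$. Letting $s\uparrow t_1$ gives $\varphi=0$. ∎

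## 4. Moving multipliers off the unit circle

We first need an elementary lemma of Wronskian type.

**Lemma 7.** *Let $\Psi$ be a finite-dimensional space of smooth maps on a box $B$. Suppose that no nonzero element vanishes on a nonempty open set. Then there is a box $B'\subset B$ at no point of which a nonzero element is flat.*

*Proof.* Let $\Psi_k(z)\subset\Psi$ be the subspace of elements with zero $k$-jet at $z$. Choose $(k,z_0)$ minimizing its dimension. By minimality and upper semicontinuity, $\Psi_k(z)=\Psi_{k+1}(z)$ has constant dimension on a box $B'\ni z_0$. These spaces therefore form a smooth subbundle of $B'\times\Psi$.

Let $z\mapsto\psi_z$ be a smooth section. Differentiate the identities $(\partial^\mu\psi_z)(z)=0$, for $|\mu|\le k$, with respect to $z$. Since $\psi_z\in\Psi_{k+1}(z)$, we find that the derivatives of the section also lie in $\Psi_k(z)$. The subbundle is thus constant. Its elements vanish on $B'$, so it is zero. ∎

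Let $\delta>0$. For a compact operator $S$ with no eigenvalue of modulus $e^{\pm\delta}$, put
$$\Lambda_\delta(S)=\sum_{e^{-\delta}<|\mu|<e^\delta}\log|\mu|,$$
where the sum runs over eigenvalues with algebraic multiplicity. Let $P_S$ be the Riesz projection for this annulus.

Fix one such operator $\Pi$, and put $P=P_\Pi$ and $E=\operatorname{ran}P$. For $S$ near $\Pi$,
$$\Lambda_\delta(S)=\log|\det(PSP_S|_E)|-\log|\det(PP_S|_E)|.$$
So $\Lambda_\delta$ is real-analytic. Every derivative $\dot P$ of a family of projections satisfies $P\dot PP=0$, and hence
$$\Lambda_\delta'(\Pi)\dot S=\operatorname{tr}\big((\Pi|_E)^{-1}P\dot S|_E\big). \tag{5}$$

**Proposition 8.** *Let $f$ be rigid and let $\gamma$ be a nonhyperbolic critical element. Let $\delta$ be so small that all multipliers with $e^{-\delta}\le|\mu|\le e^\delta$ have modulus one. Then there are $g,\tilde g\in\mathcal D$, vanishing on the graph of $\gamma$, with the following property. If $\Pi_\varepsilon$ is the monodromy of $\gamma$ for $f+\varepsilon_1g+\varepsilon_2\tilde g$, then $\varepsilon\mapsto\Lambda_\delta(\Pi_\varepsilon)$ has a nonzero derivative of order one or two at $\varepsilon=0$.*

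*Proof.* Let the solution $p$ parametrize $\gamma$. We work in $H$, with $\Pi=U(T,0)$ and $n=n(\gamma)=\dim E$.

Choose a basis $v_1(0),\dots,v_n(0)$ of $E$, and define $\phi_i\in H$ by
$$(\Pi|_E)^{-1}Pw=\sum_i\langle\phi_i,w\rangle v_i(0).$$
Put $v_i(t)=U(t,0)v_i(0)$ and $\psi_i(t)=U(T,t)^*\phi_i$. These are smooth solutions of $Lv=0$ and $L^*\psi=0$ on $\Omega\times(0,T)$. They satisfy
$$\langle\psi_i(t),v_k(t)\rangle=\delta_{ik}, \tag{6}$$
so each family is linearly independent at every time. Formula (5) becomes
$$\Lambda'_\delta(\Pi)\dot S=\sum_i\langle\phi_i,\dot Sv_i(0)\rangle. \tag{7}$$

**Equilibria.** Take $g=\rho(x)\chi(\zeta)(\zeta^0-p(x))$, where $\rho\in C_c^\infty(\Omega)$ and the cutoff $\chi$ equals one near the range of $jp$. By Duhamel's formula and (7), the first derivative is
$$\sum_i\int_0^1\!\!\int_\Omega\rho\,\psi_i\cdot v_i\,dx\,dt.$$
As $\rho\uparrow1$, this tends to $n>0$.

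**Periodic orbits.** Put $q=p_t$. Assume that $\partial_{\varepsilon_1}\partial_{\varepsilon_2}\Lambda_\delta(\Pi_\varepsilon)$ vanishes at $0$ for all $g,\tilde g\in\mathcal D$ that vanish on the graph of $\gamma$. We show that $n=1$, contradicting nonhyperbolicity.

*Step 1: a point and a covector.* Take a box $B\Subset\Omega\times(0,T)$ as in Lemma 5. By (F4) and (6), Lemma 7 applies to the span of the $\psi_i$. Fix any $z'=(y,s)$ in the resulting box $B'$.

Put $m=1$ in class (A) and $m=0$ in class (B). For $\ell\in J^*$, let $\ell^{\rm top}$ be the part of $\ell$ acting on derivatives of order $m$. Fix $\ell$ with
$$\ell(jq(z'))=0,\qquad \ell^{\rm top}\ne0. \tag{8}$$
Such covectors exist. In class (A), any $\ell^{\rm top}$ can be completed to one because $q(z')\neq0$. In class (B) they exist because $N\ge2$. They form the complement of a proper subspace of the annihilator of $jq(z')$, so they span that annihilator.

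Extend $\ell$ by orthogonal projection to a smooth field $\ell_z$ on $B$ with $\ell_z(jq(z))=0$. Define
$$\psi=\sum_i\ell(jv_i(z'))\,\psi_i.$$
We will prove that $\psi$ is flat at $z'$.

*Step 2: the second variation.* Let $e_a,e_b$ be coordinate vectors of $\mathbb R^N$. Take $\rho_1,\rho_2\in C_c^\infty(B)$, with the support of $\rho_1$ strictly earlier in time than that of $\rho_2$. By Lemma 5(2), there are $g,\tilde g$ realizing
$$M_1(z)\zeta=\rho_1(z)\ell_z(\zeta)e_b,\qquad M_2(z)\zeta=\rho_2(z)\ell_z(\zeta)e_a.$$
Then $\Pi_\varepsilon$ is the monodromy of $v_t=D\Delta v+(A+\varepsilon_1M_1+\varepsilon_2M_2)jv$. By (F2), its Duhamel series converges in $\mathcal L(H)$. At $\varepsilon=0$ it gives
$$\partial_k\Pi=\int_0^TU(T,t)M_k(t)\,jU(t,0)\,dt,$$
$$\partial_1\partial_2\Pi=\iint_{t'<t}U(T,t)M_2(t)\,jU(t,t')M_1(t')\,jU(t',0)\,dt'\,dt.$$
The term with $M_1$ and $M_2$ in the other order vanishes because of the supports.

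For $z\in B$, define evaluation operators on $H$ by
$$\mathsf V(z)w=(jU(t,0)w)(x),\qquad \mathsf W(z)w=(U(T,t)^*w)(x).$$
By hypoellipticity and the closed graph theorem, the underlying solution maps are continuous from $H$ to $C^\infty(\Omega\times(0,T))$. Hence $\mathsf V$ and $\mathsf W$ are smooth in operator norm. So are the operators of rank at most one
$$Y_c(z)w=\ell_z(\mathsf V(z)w)\,\mathsf W(z)^*e_c.$$
In this notation, $\partial_1\Pi=\int\rho_1Y_b\,dz$ and $\partial_2\Pi=\int\rho_2Y_a\,dz$.

Our assumption says that
$$\Lambda_\delta'(\Pi)\,\partial_1\partial_2\Pi=-\Lambda_\delta''(\Pi)(\partial_1\Pi,\partial_2\Pi).$$
By (7), the left side equals
$$\sum_i\iint\rho_2(z)\rho_1(z'')\;\psi_i^a(z)\;\ell_z\big(j_xG(z,z'')e_b\big)\;\ell_{z''}(jv_i(z''))\,dz''\,dz.$$
Let $\rho_1$ and $\rho_2$ tend to Dirac masses at $z'$ and at a point $z=(x,t)\in B$ with $t>s$. We obtain
$$\psi^a(z)\,k_b(z)=\Theta_{ab}(z)\qquad(z\in B,\ t>s), \tag{9}$$
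where
$$k_b(z)=\ell_z\big(j_xG(z,z')e_b\big),\qquad \Theta_{ab}(z)=-\Lambda''_\delta(\Pi)\big(Y_b(z'),Y_a(z)\big).$$
The function $\Theta_{ab}$ is smooth on all of $B$, including at $z'$.

*Step 3: flatness.* The function $k_b$ is smooth on $B\setminus\{z'\}$ and vanishes for $t<s$. It is therefore flat at each $(x,s)\in B$ with $x\ne y$. Differentiating (9) and letting $t\downarrow s$ shows that $\Theta_{ab}$ is flat at these points. By continuity, $\Theta_{ab}$ is flat at $z'$.

Put $z_r=(y+r\xi,s+r^2\eta)$ with $\eta>0$. By (2),
$$r^{d+m}k_b(z_r)\longrightarrow\ell^{\rm top}\big(\nabla^m_\xi G_0(\xi,\eta)e_b\big).$$
Since $\ell^{\rm top}\ne0$, we can choose $b$ so that this limit is nonzero on a nonempty open set of $(\xi,\eta)$. On that set, (9) gives $\psi^a(z_r)=O(r^i)$ for every $i$.

The coefficient of $r^i$ in the Taylor expansion of $\psi^a(z_r)$ is a polynomial in $(\xi,\eta)$. It is the part of parabolic degree $i$ of the Taylor series of $\psi^a$ at $z'$. It vanishes on an open set, so it is zero. As $a$ was arbitrary, $\psi$ is flat at $z'$.

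*Step 4: conclusion.* By the choice of $B'$, we have $\psi=0$, so $\ell(jv_i(z'))=0$ for every $i$. This holds for all $z'\in B'$ and all $\ell$ satisfying (8). Thus $jv_i=c_i\,jq$ on $B'$, with smooth scalar functions $c_i$.

By (R2), each $c_i$ is constant. By (F4), $v_i(s)=c_iq(s)$ on all of $\Omega$. The $v_i(s)$ are linearly independent, so $n=1$. ∎

## 5. Proof of the theorems

Fix an integer $R$. In this section we consider only orbits with $\sup|ju|<R$, and we identify nonlinearities with their restrictions to $K_R$.

Call a subset of $C^2_R$ *thin* if it is contained in a countable union of locally closed sets $\mathcal B$, each satisfying $\mathbb P(f_\omega\in\mathcal B)=0$ for every random family. We use the following form of the Sard–Smale theorem (compare [14]).

**Lemma 9.** *Let $W,Z$ be separable Banach spaces, and let $\Phi$ be a regular map from an open subset of $W\times C^2_R$ to $Z$. Assume that:*

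* *$\partial_w\Phi$ is Fredholm at every zero;*
* *$\operatorname{ran}\partial_w\Phi+\partial_f\Phi(\mathcal D)$ is dense in $Z$ at every zero $(w,f)$ with $f$ rigid.*

*Then the set of $f$ for which $0$ is a critical value of $\Phi(\cdot,f)$ is thin.*

*Proof.* The dense subspace in the second hypothesis contains a closed subspace of finite codimension, so it equals $Z$.

Near any zero, Lyapunov–Schmidt reduction replaces $\Phi=0$ by $\phi(y,f)=0$. Here $\phi$ is regular, and both $y$ and the values of $\phi$ are finite-dimensional. The reduction preserves surjectivity of the partial derivative and of the total derivative.

By separability, countably many such charts cover the zero set. We may take them of the form $Y\times\mathcal N$, with $\mathcal N$ open in $C^2_R$ and $Y$ a compact ball inside the domain of the reduction. For each chart put
$$\mathcal B=\{f\in\mathcal N:\ \phi(y,f)=0\text{ and }\partial_y\phi(y,f)\text{ is not onto, for some }y\in Y\}.$$
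This set is relatively closed in $\mathcal N$.

Suppose that $f_\omega\in\mathcal B$ is rigid, and let $y$ be a corresponding point. Since the $g_k$ have dense span, the derivative of $\phi(y,f_\omega)$ in $(y,\omega_1,\dots,\omega_l)$ is onto for some $l$.

Fix $l$ and $(\omega_i)_{i>l}$. The zeros at which this derivative is onto form a smooth manifold. Those at which $\partial_y\phi$ is not onto are the critical points of its projection to $\mathbb R^l$. By Sard's theorem, their image is null. For each $l$, the corresponding set of $\omega$ is $\sigma$-compact, so Fubini's theorem applies. Together with Lemma 3, this gives $\mathbb P(f_\omega\in\mathcal B)=0$. ∎

We now show that each failure of the Kupka–Smale property occurs only for a thin set of $f$.

### Step 1: nondegeneracy

For equilibria, take $\Phi(e,f)=D\Delta e+f(\cdot,je)$, mapping the domain of the Laplacian to $L^\nu$. Its $e$-derivative is Fredholm of index zero, and $\partial_f\Phi(\mathcal D)$ contains $C_c^\infty(\Omega)$. By Lemma 9, outside a thin set all equilibria have invertible linearization.

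For periodic orbits, take
$$\Phi(u_0,T,f)=S_f(T)u_0-u_0.$$
The zeros at which $T$ is the minimal period of a nonconstant solution are relatively open among all zeros. Indeed, every other zero has a period in $[T/3,T/2]$, and this property passes to limits. Restrict $\Phi$ to an open set whose zeros are exactly those with minimal period.

At such a zero, the derivative in $(u_0,T)$ is
$$(v,\theta)\mapsto(\Pi-I)v+\theta\,u_t(0).$$
It is Fredholm, and it is onto exactly when $1$ is an algebraically simple multiplier. Lemma 6 gives the density hypothesis of Lemma 9. So, outside a thin set, $1$ is a simple multiplier of every periodic orbit.

We call critical elements with these properties *nondegenerate*.

### Step 2: hyperbolicity

By the implicit function theorem, a nondegenerate critical element continues to a locally unique branch $\gamma_f$, for $f$ in an open set $\mathcal N\subset C^2_R$. For a periodic orbit we fix the phase by a transverse hyperplane, and uniqueness is among orbits of nearby period. The zero sets in Step 1 are separable, so countably many branches contain all nondegenerate critical elements of all $f$.

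Fix a branch. By (F1), its monodromy $\Pi_f$ is continuous on $\mathcal N$ and is $C^k$ on $\mathcal N\cap C_R^{k+2}$. Hence
$$\mathcal B=\{f\in\mathcal N:\gamma_f\text{ is not hyperbolic}\}$$
is relatively closed.

Suppose that $f_\omega\in\mathcal B$ is rigid. For a small rational $\delta$, the function $\lambda_\delta(f)=\Lambda_\delta(\Pi_f)$ is defined near $f_\omega$ and vanishes at $f_\omega$. By local uniqueness, the perturbations of Proposition 8 leave $\gamma_f$ unchanged. So the first or second differential of $\lambda_\delta$ on $C^4_R$ is nonzero at $f_\omega$. Since the $g_k$ have dense span, there is $l$ such that $\lambda_\delta(f_\omega)$ has a nonzero derivative of order one or two in $(\omega_1,\dots,\omega_l)$.

For a smooth function on an open subset of $\mathbb R^l$, zeros of this kind form a null set. Indeed, each is a regular zero either of the function or of one of its first partial derivatives. Apply Fubini's theorem, take the union over $l$ and $\delta$, and use Lemma 3. This gives $\mathbb P(f_\omega\in\mathcal B)=0$.

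Thus, outside a thin set, all critical elements are hyperbolic.

### Step 3: transversality

By separability again, countably many branches equipped with the data of (F5) contain all hyperbolic critical elements. Fix two of them, $\gamma^-_f$ and $\gamma^+_f$, possibly equal.

Let $\iota(w,f)$, for $w\in Q^u$, be the graph parametrization of $V^u_f$ for $\gamma_f^-$. Write $V^s_f$ for $\gamma_f^+$ as the zero set of a submersion $\sigma(\cdot,f)$ from an open subset of $X$ to a finite-dimensional space. In the periodic case, $\sigma$ includes the equation of the hyperplane. Both $\iota$ and $\sigma$ are regular. On the open set where it makes sense, put
$$\Phi(w,t_1,f)=\sigma\big(S_f(t_1)\iota(w,f),f\big),\qquad t_1>0.$$

A zero of $\Phi$ gives a solution $u$ on $\mathbb R$ that approaches $\gamma_f^\pm$ as $t\to\pm\infty$. Conversely, after a time translation, every orbit connecting them gives zeros with arbitrarily large $t_1$. The derivative in $(w,t_1)$ is onto exactly when
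$$U(t_1,0)\,T_{u(0)}V^u_f+\mathbb R\,u_t(t_1)+T_{u(t_1)}V^s_f=X.$$
This is transversality at time $t_1$. By invariance, it implies transversality at earlier times.

We check the density hypothesis of Lemma 9 at a zero with $f$ rigid. If $u$ is constant or periodic, then it parametrizes $\gamma_f^-=\gamma_f^+$, and the last display holds by hyperbolicity.

Otherwise $u$ is a connecting orbit. Let $g\in\mathcal D$ satisfy $g\circ\hat u=0$ for $t\notin(0,t_1)$. The half-orbits $u|_{(-\infty,0]}$ and $u|_{[t_1,\infty)}$ remain solutions for $f+\varepsilon g$. The characterization in (F5) then gives, for small $\varepsilon$,
$$\iota(w,f+\varepsilon g)=u(0),\qquad\sigma(u(t_1),f+\varepsilon g)=0.$$
Consequently
$$\partial_f\Phi\cdot g=\partial_u\sigma\int_0^{t_1}U(t_1,s)\,g(\cdot,ju(s))\,ds.$$
Since $\partial_u\sigma$ is onto, Lemma 6 shows that these vectors fill the target space. By Lemma 9, nontransverse connections between the two branches occur only for a thin set of $f$.

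### Conclusion

Every critical element and every connecting orbit is bounded in $C^1(\overline\Omega)$. By Steps 1–3, there are therefore countably many locally closed sets $\mathcal B_i\subset C^2_{R_i}$ such that:

* if $f$ is not Kupka–Smale, then $f|_{K_{R_i}}\in\mathcal B_i$ for some $i$;
* each $\mathcal B_i$ has probability zero for every random family.

This proves **Theorem 2**.

For Theorem 1, fix $\mathcal B=\mathcal B_i$ and $R=R_i$. Let $\widetilde{\mathcal B}\subset\mathcal F^r$ be the preimage of $\mathcal B$ under restriction. It is locally closed, so it is nowhere dense provided its interior is empty.

Suppose that $f$ is an interior point. Choose a smooth cutoff $\chi(\zeta)$, equal to one for $|\zeta|\le R$ and supported in $|\zeta|<R+1$. There are a finite $m\le r$ and $\varepsilon>0$ such that
$$f+\chi\,(f'-f)\in\widetilde{\mathcal B}\qquad\text{whenever } f'\in\mathcal F^\infty\text{ and }\|f'-f\|_{C^m_{R+1}}<\varepsilon.$$
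Every such $f'$ therefore restricts to an element of $\mathcal B$.

Approximate $f$ on $K_{R+1}$ by a smooth function, and take the $g_k$ small. This gives a random family all of whose members satisfy the inequality above. Then $\mathbb P(f_\omega\in\mathcal B)=1$, a contradiction.

So each $\widetilde{\mathcal B}$ is nowhere dense, which proves **Theorem 1**. ∎
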